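\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Aut}{Aut}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\DD}{\mathcal D}
\newcommand{\even}{\Omega\mathcal M_4(6)^{\mathrm{even}}}
\numberwithin{equation}{section}
\title[Teichm\"uller curves in the even minimal stratum of genus four]
{Teichm\"uller curves with cubic or quartic trace field in $\even$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We classify the Teichm\"uller curves in $\even$ whose trace field has degree at least three. There is exactly one, the $E_8$ curve of the triangle with angles $(\pi/5,\pi/3,7\pi/15)$. In particular, it is the only algebraically primitive Teichm\"uller curve in this component.
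\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $(X,\omega)$ be a Veech surface of genus $g$ with Teichm\"uller curve $C$. The traces of its Veech group generate a totally real field $K$ of degree $d\le g$, and $C$ is called \emph{algebraically primitive} when $d=g$. Outside genus two and the regular polygons, only two such curves are known (see \cite{FL}): the $E_7$ curve in $\Omega\mathcal M_3(3,1)$ and the $E_8$ curve in $\even$ \cite{Vor,KS,Lei}. The second has trace field $\Q(\cos(\pi/15))$. It is generated by the unfolding of the triangle $(\pi/5,\pi/3,7\pi/15)$, namely
\begin{equation}\label{eq:E8}
 X:\ y^3+x^5+1=0,\qquad \omega=dx/y^2.
\end{equation}
Eskin--Filip--Wright \cite{EFW} showed that each genus contains finitely many Teichm\"uller curves with $d\ge3$, but their proof does not identify them. For the hyperelliptic components, Lee \cite{Lee1,Lee2} obtained classifications of the algebraically primitive curves. In $\Omega\mathcal M_4(6)$, the orbit closures of rank two are known by \cite{AA,SY}. Here we determine all curves with $d\ge3$ in the component of the $E_8$ curve.

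\begin{theorem}\label{thm:main}
The following hold in $\even$.
\begin{enumerate}
\item The curve generated by \eqref{eq:E8} is the only algebraically primitive Teichm\"uller curve.
\item No Teichm\"uller curve has a cubic trace field.
\end{enumerate}
\end{theorem}

There is no such finite list for $d=2$, since this component contains the infinite family of Prym curves \cite{McM,LN}. We do not treat the other components in genus four.

\subsection{Strategy of proof}
\begin{itemize}
\item The rest of Section~\ref{sec:intro} attaches an orthogonal frame to each cusp.
\item Section~\ref{sec:HN} uses the Harder--Narasimhan filtration to define modular forms $\delta$ and $a$ on $C$. It also shows that certain normalized moments of the eigenforms are constant along $C$.
\item Section~\ref{sec:zeros} studies these moments near a zero of $a$. If $\delta\not\equiv0$, one of the zeros is the surface \eqref{eq:E8}. If $\delta\equiv0$, the moments satisfy an extra relation.
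\item Section~\ref{sec:galois} turns this relation into a tridiagonal matrix at a cusp and studies the Galois action on it.
\item Section~\ref{sec:six} reduces the remaining Galois actions to six matrices and excludes them. Hence $\delta\equiv0$ does not occur.
\end{itemize}

\subsection{Eigenspaces at the cusps}

Throughout, $C$ is a Teichm\"uller curve in $\even$ with $d\ge3$, and $P$ is the zero of $\omega$. We replace $C$ by a finite cover carrying a semistable family over its compactification $\overline C$. By \cite{Mol}, the real cohomology of the fibers is an orthogonal sum
\[
 V_0\oplus V_1\oplus V_2\oplus V_3
\]
of variations of Hodge structure of rank two. Here $V_0$ is the tautological summand, and $d$ of the summands are its Galois conjugates. If $d=3$, the remaining one is defined over $\Q$. Thus $\Aut(\C)$ permutes the $V_j\otimes\C$ through a group $G\subset S_4$, and the orbit of $0$ has $d$ elements.

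Consider a cusp with $n$ cylinders, of core curves $\ell_k$, circumferences $c_k$ and heights $h_k$. The moduli are commensurable \cite{Vee}, so there are $m_k\in\Q_{>0}$ proportional to $h_k/c_k$. We give $\R^n$ the inner product $(v,v')_m=\sum_km_kv_kv_k'$. Let $W_j\subset\R^n$ be the image of $V_j$ under evaluation on the $\ell_k$. The following is a form of the duality between circumferences and heights in \cite{BM}.

\begin{proposition}\label{prop:cusp}
We have $\dim W_j\le1$, and $\R^n$ is the orthogonal sum of the $W_j$. The group $\Aut(\C)$ permutes the $W_j\otimes\C$ through $G$. The $c_k$ span a $\Q$-vector space of dimension $d$.
\end{proposition}

\begin{proof}
There is only one zero, so the stable curve is irreducible and the $\ell_k$ are independent in homology. Hence the $W_j$ span $\R^n$. The logarithm $L$ of the local monodromy is nilpotent and preserves each $V_j$. Moreover, $L\alpha\cup\alpha'$ is a fixed nonzero multiple of $\sum_km_k\alpha(\ell_k)\alpha'(\ell_k)$. This proves the first assertion. The second holds because evaluation is defined over $\Q$. Finally, $(c_k)$ spans $W_0$, and the smallest rational subspace containing $W_0$ is the sum of its $d$ conjugates.
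\end{proof}

\section{The Harder--Narasimhan filtration and conserved moments}\label{sec:HN}

\subsection{The modular forms $\delta$ and $a$}

The extended Hodge bundle is the sum of the line bundles $\mathcal L_j=V_j^{1,0}$. Let $\mathcal N$ be the cotangent line bundle at $P$. Then $\mathcal N^7\cong\mathcal L_0$, so $\deg\mathcal N>0$.

\begin{proposition}\label{prop:HN}
We can number $V_1,V_2,V_3$ so that generators of $\mathcal L_0,\mathcal L_1,\mathcal L_2,\mathcal L_3$ have exact orders $6,3,0,1$ at $P$ on every fiber over $\overline C$. Each $\mathcal L_j$ has positive degree.
\end{proposition}

\begin{proof}
Yu--Zuo \cite[Section~3]{YZ} prove that $P$ has gap sequence $1,2,4,7$ on every fiber, including the cusps. They also prove that the filtration by vanishing order is the Harder--Narasimhan filtration, with quotients of degrees $7,4,2,1$ times $\deg\mathcal N$. As in \cite[Lemma~4.4]{BHM}, uniqueness of this filtration shows that each of its steps is a sum of some of the $\mathcal L_j$.
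\end{proof}

Let $R$ be the ring of functions on a fiber with poles only at $P$, and write $\deg$ for the pole order. Choose a local coordinate $w$ with $\omega=w^6dw$. Divide generators of the $\mathcal L_j$ by $\omega$ and normalize the quotients as
\[
 u_0=1,\qquad x=u_1=-w^{-3}+\cdots,\qquad u_2=w^{-6}+\cdots,\qquad Y=u_3=w^{-5}+\cdots.
\]
They form a basis of the elements of degree at most six, so
\begin{equation}\label{eq:square}
 x^2=u_2+\delta Y+ex+a.
\end{equation}
Rescaling $w$ shows that $\delta$ and $a$ are holomorphic sections of $\mathcal N$ and $\mathcal N^6$ over $\overline C$.

The functions $x,Y$ generate $R$. There are unique $\beta,\gamma$ for which $y=Y+\beta x+\gamma$ satisfies an equation
\[
 F=y^3+A(x)y+B(x)=0,\qquad A=\sum_{n\le3}A_nx^n,\qquad B=x^5+\sum_{n\le4}B_nx^n.
\]
Comparing leading terms gives $\omega=dx/F_y$.

\subsection{Conserved moments}

We now work on the Teichm\"uller disk, with a parameter $\tau$ in which the periods of $\omega$ are affine. A dot denotes $d/d\tau$, and $\nabla$ is the corresponding Gauss--Manin derivative. Thus $\nabla^2\omega=0$.

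Write $\Res$ for \emph{minus} the residue at $P$. For meromorphic forms regular away from $P$, the pairing $\langle\alpha,\alpha'\rangle=\Res(\alpha'\int\alpha)$ is a constant multiple of the cup product. Define
\[
 \theta(p)=\langle\nabla\omega,p\omega\rangle,\qquad p\in R.
\]
The number $\theta(1)$ is a nonzero constant, and we rescale $\tau$ to make it $1$. Since exact forms pair to zero,
\begin{equation}\label{eq:exact}
 \theta(F_x)=\theta(F_y)=\theta(xF_y)=0.
\end{equation}
The curves $X\setminus P$ are smooth and affine. So, locally in $\tau$, we can lift $d/d\tau$ to a derivation $\DD$ preserving $R$. It is unique up to $R\,\partial_z$, where $z=\int_P\omega$.

\begin{lemma}\label{lem:res}
Let $u\in\{u_1,u_2,u_3\}$ and $q=(\DD u)\,\omega/du$. Then $\theta(p)=\Res(qp\,\omega)$ whenever $\deg p\le14$. If $\deg(up)\le13$, then
\[
 \langle u\omega,p\omega\rangle=0,\qquad
 \langle\nabla(u\omega),p\omega\rangle=\theta(up),\qquad
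 \langle\nabla^2(u\omega),p\omega\rangle=\Res(q^2p\,du).
\]
\end{lemma}

\begin{proof}
Let $n=\deg u$, and let $D$ be differentiation in $\tau$ at fixed $u$. Near $P$ we have $\DD=D+(\DD u)\partial_u$. The leading coefficient of $z$ as a series in $u^{-1/n}$ is constant, so $Dz$ and $D^2z$ are $O(w^8)$. Put $Z=\DD z$. Then
\begin{equation}\label{eq:Z}
 Z=q+Dz=q+O(w^8).
\end{equation}
The form $dZ$ represents $\nabla\omega$, and $p\omega$ has order $6-\deg p$. This proves the first formula. Also $\DD Z\in R$, because $\nabla^2\omega=0$.

Put $S=\int_Pz\,du$, so that $DS$ and $D^2S$ are $O(w^{8-n})$. The primitive $I=uz-S$ of $u\omega$ satisfies
\[
 I=O(w^{7-n}),\qquad \DD I=uZ-DS,\qquad \DD^2I=q\,\DD u+u\,\DD Z-D^2S.
\]
Multiply by $p\omega$ and take residues. The term $u\,\DD Z\in R$ contributes nothing, by the residue theorem.
\end{proof}

The $V_j$ are flat and mutually orthogonal, so $\theta(u_iu_j)=0$ for $i\ne j$. Set $b=\theta(Y^2)$. From \eqref{eq:square} we get
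\[
 \theta(x^2)=a,\qquad \theta(x^2Y)=\delta b.
\]
No $\theta(u_j^2)$ vanishes identically, since otherwise $\mathcal L_j$ would be flat and have degree zero. Hence $\nabla^2(u\omega)$ is a combination of $u\omega$ and $\nabla(u\omega)$ with meromorphic coefficients. Pairing with $u\omega$ determines the second coefficient, and Lemma~\ref{lem:res} gives
\begin{equation}\label{eq:PF}
 \Res(q^2p\,du)=\theta(up)\,\frac{d}{d\tau}\log\theta(u^2),\qquad \deg(up)\le13.
\end{equation}

\begin{proposition}\label{prop:conserved}
If $3i+5j\le13$, then $\theta(x^iY^j)^2/(a^ib^j)$ is constant.
\end{proposition}

\begin{proof}
Let $h=x^iY^j$. Differentiate $\theta(h)=\Res(Zh\omega)$. Since $\DD Z\in R$ and $\DD\omega=dZ$,
\[
 \frac{d}{d\tau}\theta(h)=\Res\bigl(Z(\DD h)\omega-\tfrac12Z^2dh\bigr).
\]
Expand by the Leibniz rule. A factor $u$ of $h=up$ contributes
\[
 \Res\bigl((Zq-\tfrac12Z^2)p\,du\bigr)=\tfrac12\Res(q^2p\,du)-\tfrac12\Res\bigl((Z-q)^2p\,du\bigr).
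\]
The last residue vanishes by \eqref{eq:Z}. So \eqref{eq:PF} gives $\frac{d}{d\tau}\theta(h)=\frac12(i\dot a/a+j\dot b/b)\,\theta(h)$.
\end{proof}

\subsection{Values at the cusps}

At a cusp, let $v_j$ be a unit vector of $W_j$ whenever $W_j\ne0$. Products and quotients of vectors are taken componentwise.

\begin{lemma}\label{lem:limit}
If $W_j\neq0$, the values of $u_j$ at the nodes are $\lambda_jv_j/v_0$ with $\lambda_j\ne0$, and $\theta(u_j^2)$ tends to $\lambda_j^2$. The form $a$ is nonzero at every cusp. Some cusp has four cylinders.
\end{lemma}

\begin{proof}
The residue vector of $u_j\omega$ lies in $W_j\otimes\C$, and these vectors span $\C^n$. This gives the values at the nodes. Normalize $\omega$ to have constant periods along the $\ell_k$. Then $\nabla\omega$ is proportional to the Poincar\'e dual of $\sum h_k\ell_k$, so
\[
 \theta(p)=\frac{\sum_kh_k\int_{\ell_k}p\omega}{\sum_kh_kc_k}.
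\]
For $p=u_j^2$ this tends to the average of its values at the nodes, with weights $m_kv_{0,k}^2$. That average is $\lambda_j^2$.

We have $n\ge d\geq3$. If $W_j=0$, then $u_j\omega$ is holomorphic on the normalization, which has genus one. It does not vanish at $P$, so $j=2$. Thus $W_1\ne0$ and $a\ne0$ at every cusp.

If every cusp had three cylinders, then $d=3$ and the rational summand would have trivial monodromy at all cusps. The $j$-invariant of its family of elliptic curves would be holomorphic on $\overline C$, hence constant. This contradicts the positivity of the degrees in Proposition~\ref{prop:HN}.
\end{proof}

\section{The zeros of $a$}\label{sec:zeros}

The goal of this section is the following alternative.

\begin{theorem}\label{thm:alternative}
If $\delta\not\equiv0$, then $C$ is generated by \eqref{eq:E8}. If $\delta\equiv0$, then $\theta(u_2^2)=a^2$.
\end{theorem}

\subsection{Equations for the moments}

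Take $u=x$ in Lemma~\ref{lem:res}, so that $qF_y=\DD x\in R$. Put
\[
 \mu_i=\Res(qx^i\omega),\qquad \nu_i=\Res(qx^iy\,\omega),\qquad
 M_0=\sum_{i\ge0}\mu_ix^{-i-1},\qquad M_1=\sum_{i\ge0}\nu_ix^{-i-1}.
\]
Then $\mu_i=\theta(x^i)$ for $i\le4$ and $\nu_i=\theta(x^iy)$ for $i\le3$. In particular,
\[
 \mu_0=1,\quad\mu_1=0,\quad\mu_2=a,\qquad
 \nu_0=\gamma,\quad\nu_1=\beta a,\quad\nu_2=\gamma a+\beta\mu_3+\delta b.
\]

Let $\Tr$ be the trace to the $x$-line. Then $\Res(f\,dx)$ is the coefficient of $x^{-1}$ in $\Tr f$, and $\Tr(y^i/F_y)=0,0,1,0,-A$ for $i=0,\dots,4$. Since $\Res(qp\,\omega)=0$ for $p\in F_yR$, it follows that $q$ and
\[
 M_0\,(y^2+\tfrac23A)+M_1\,y
\]
have the same residue pairing with all of $R\omega$. By duality they differ by an element of $R$, and we adjust $\DD$ to make them equal. Write $H=A^2/3=\sum H_nx^n$. Then
\begin{equation}\label{eq:Dx}
 \DD x=-U_1y-U_2,\qquad U_1=3BM_0+2AM_1,\qquad U_2=3BM_1-2HM_0.
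\end{equation}
In particular, $U_1$ and $U_2$ are polynomials in $x$.

Set $T_l=\Res(q^2x^l\,dx)$ and
\[
 \Gamma_n(i,j)=3B_n(\mu_i\nu_j+\mu_j\nu_i)+2A_n\nu_i\nu_j-2H_n\mu_i\mu_j,
\]
where $B_5=1$ and coefficients outside the range of a polynomial are zero. We have
\[
\Tr q^2=2HM_0^2-6BM_0M_1-2AM_1^2,
\]
so $T_l=-\sum_{i,j\ge0}\Gamma_{i+j+1-l}(i,j)$. For fixed $i<l$, the sum over $j$ is the coefficient of $x^{i-l}$ in $\mu_iU_2+\nu_iU_1$, which is zero. The same holds with $i,j$ exchanged. Together with \eqref{eq:PF}, this yields
\begin{equation}\label{eq:T}
 T_l=\sum_{i,j<l}\Gamma_{i+j+1-l}(i,j)-\sum_{i,j\ge l}\Gamma_{i+j+1-l}(i,j)
 =\frac{\dot a}{a}\,\mu_{l+1},\qquad 0\le l\le3.
\end{equation}

We use the abbreviations
\begin{gather*}
 \kappa=\dot a/a+6\nu_3,\qquad \xi=3\nu_4+3B_4\nu_3-2H_6\mu_5,\\
 \Lambda=6B_0\gamma+2A_0\gamma^2-2H_0,\qquad \Pi=6B_0+4A_0\gamma,\\
 \Xi=2A_0\nu_1^2+6B_1a\nu_1+4A_1\nu_1\nu_2+6B_2a\nu_2+2A_2\nu_2^2-2H_2a^2.
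\end{gather*}
By Proposition~\ref{prop:conserved} and \eqref{eq:square}, there is a constant $\Delta$ with
\begin{equation}\label{eq:Delta}
 \Delta a^2=\mu_4-\mu_3^2/a-2a^2=\theta(u_2^2)+\delta^2b-a^2.
\end{equation}

\begin{lemma}\label{lem:local}
At a zero of $a$, the function $\kappa$ has a simple pole. Near it, $\Xi=O(a^2)$ and
\begin{align}
 \kappa a&=\Lambda+O(a^2),\label{eq:l1}\\
 \kappa\mu_3&=a(\Pi\beta-2\xi)+O(a^2),\label{eq:l2}\\
 \kappa\Delta a^2&=\Pi\,\delta b+\Xi+O(|a|^{5/2}).\label{eq:l3}
\end{align}
\end{lemma}

\begin{proof}
Proposition~\ref{prop:conserved} gives $\mu_3=O(|a|^{3/2})$, $\mu_4=O(a^2)$ and $\delta b=O(a)$. Hence $\nu_1,\nu_2=O(a)$ and $\Xi=O(a^2)$. Expanding \eqref{eq:T} gives
\begin{align*}
 T_1&=\Lambda-6\nu_3a+O(a^2),\\
 T_2&=a(\Pi\beta-2\xi)-6\nu_3\mu_3+O(a^2),\\
 T_3&=2a\Lambda+\mu_3(\Pi\beta-2\xi)+\Pi\,\delta b+\Xi-6\nu_3\mu_4+O(a^3).
\end{align*}
The first two lines are \eqref{eq:l1} and \eqref{eq:l2}. Substituting them in the third gives \eqref{eq:l3}.
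\end{proof}

\subsection{Locating the triangle}

\begin{proof}[Proof of Theorem~\ref{thm:alternative}]
The section $a$ has $6\deg\mathcal N>0$ zeros, none of them at a cusp. If $\delta\equiv0$, the right side of \eqref{eq:l3} is $O(a^2)$ at any of these zeros. Since $\kappa$ has a pole, $\Delta=0$. The second assertion now follows from \eqref{eq:Delta}.

Suppose $\delta\not\equiv0$. As $\delta$ has $\deg\mathcal N$ zeros, some zero of $a$ satisfies $\ord a\ge6\ord\delta$. Translate $\tau$ so that this zero is $\tau=0$. Proposition~\ref{prop:conserved} for $x^2Y$ says that $\delta^2b/a^2$ is a nonzero constant. Hence
\begin{equation}\label{eq:ordb}
 \ord b=2(\ord a-\ord\delta)\ge\tfrac53\ord a.
\end{equation}
In particular $b(0)=\dot b(0)=0$. By the same proposition, $\theta$ kills every nonconstant monomial $x^iY^j$ of degree at most $13$ when $\tau=0$.

At $\tau=0$, write $F=f(x,Y)=\sum f_{ij}x^iY^j$. The first two relations in \eqref{eq:exact} give $f_{10}=f_{01}=0$. The third, divided by $a$, gives $f_{11}=0$ in the limit. Since the fiber is smooth, $f_{00}\ne0$. In terms of $A$ and $B$, at $\tau=0$ we have
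\begin{gather*}
 A_0=-3\gamma^2,\qquad A_1=-6\beta\gamma,\qquad B_1=6\beta\gamma^2,\\
 f_{00}=B_0-2\gamma^3,\qquad f_{20}=B_2+A_2\gamma-3\beta^2\gamma.
\end{gather*}
Since $\nu_1/a\to\beta$ and $\nu_2/a\to\gamma$, substitution gives
\begin{equation}\label{eq:limits}
 \Pi\to6f_{00},\qquad \Xi/a^2\to6\gamma f_{20}.
\end{equation}

\emph{Step 1: $f_{20}=0$.}
In this step we apply Lemma~\ref{lem:res} with $u=Y$, at $\tau=0$. Put
\[
 g=\frac{f(x,0)-f_{00}}x,\qquad q_0=-\frac gY.
\]
If $Y$ divides $p$, then $\Res(q_0p\,\omega)=0$. Since $\omega=-dY/f_x$, taking the trace to the $Y$-line shows that $\Res(q_0x^i\omega)$ is the coefficient of $x^{-1}$ in $gx^i/f(x,0)$. This is $1$ for $i=0$ and $0$ for $1\le i\le4$. So $q-q_0$ pairs to zero with $p\omega$ whenever $\deg p\le13$.

By Serre duality, $q-q_0\in R+O(w^7)$. After adjusting $\DD$ we may assume $q-q_0=O(w^7)$. Then $(q-q_0)^2Y\,dY$ is regular at $P$, while $qq_0Y\,dY=-g(\DD Y)\omega$ has no residue. Let $x_1,\dots,x_5$ be the roots of $f(x,0)$. We obtain
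\[
 0=\dot b=\Res(q^2Y\,dY)=-\Res\Bigl(g^2\frac{dY}Y\Bigr)=-f_{00}^2\sum_ix_i^{-2}=2f_{00}f_{20}.
\]

\emph{Step 2: $\delta(0)=0$.}
Otherwise $\ord(\delta b)=2\ord a$ by \eqref{eq:ordb}. As before, \eqref{eq:l3} then forces $\Delta=0$. Divide \eqref{eq:l3} by $a^2$. By \eqref{eq:limits} and Step~1, we get $6f_{00}\,\delta b/a^2\to0$, a contradiction.

\emph{Step 3: vanishing orders.}
We now have $a=O(\tau^6)$ and $b=O(\tau^{10})$. Proposition~\ref{prop:conserved} and \eqref{eq:ordb} give
\[
 \mu_3=O(\tau^3a),\qquad \mu_4,\ \delta b,\ \theta(xY^2)=O(\tau^5a).
\]
From $\theta(F_y)=0$ we get $A_0=-3\gamma^2+O(\tau^6)$, so $\Lambda=6\gamma(B_0-2\gamma^3)+O(\tau^6)$. Thus \eqref{eq:l1} gives
\[
 \gamma=O(\tau^5),\qquad A_0=O(\tau^6),\qquad B_0(0)\ne0.
\]
Next, $\theta(F_x)=0$ gives $B_1=O(\tau^5)$. The case $l=0$ of \eqref{eq:T} gives $\xi=O(\tau^5)$, and then \eqref{eq:l2} gives $\beta=O(\tau^2)$. Therefore
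\[
 \theta(xy^2)=\theta(xY^2)+2\beta\delta b+\beta^2\mu_3+2\beta\gamma a=O(\tau^5a).
\]
The relation $\theta(xF_y)=0$ becomes
\begin{equation}\label{eq:A1}
 A_1=-A_2\,\mu_3/a+O(\tau^5).
\end{equation}
In particular, $j=\min(5,\ord A_1)$ is at least $3$.

\emph{Step 4: the variation of $F$.}
We compute modulo $\tau^j$, where $A_0\equiv A_1\equiv B_1\equiv0$. Taking polynomial parts in \eqref{eq:Dx} gives
\[
 U_1\equiv3(B-B_0)/x,\qquad U_2\equiv3\nu_3x-2H/x.
\]
Since $F_y(y^2+\frac23A)=2H-3By$ in $R$, we have $x\,\DD x\equiv3B_0y-3\nu_3x^2$ modulo $F_y$. Now apply $\DD$ to the equation $F=0$. As $x$ divides $F_x$ modulo $\tau^j$, we find modulo $F_y$ that
\[
 \dot Ay+\dot B\equiv-F_x\,\DD x\equiv B_0\,\frac{AA'-3B'y}{x}+\nu_3\bigl((3xA'-10A)y+3xB'-15B\bigr).
\]
The two outer expressions have degree at most $14$ and contain no $y^2$. Every nonzero multiple of $F_y$ of degree at most $14$ contains $y^2$. So the two expressions agree modulo $\tau^j$. Comparing coefficients gives
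\begin{align*}
 \dot A_0&\equiv-6B_0B_2,& \dot B_2&\equiv2B_0A_2^2-9\nu_3B_2,\\
 \dot A_1&\equiv-9B_0B_3,& \dot B_3&\equiv5B_0A_2A_3-6\nu_3B_3,\\
 \dot A_2&\equiv-12B_0B_4-4\nu_3A_2,& \dot B_4&\equiv3B_0A_3^2-3\nu_3B_4.
\end{align*}

The first row gives $B_2=O(\tau^j)$ and $A_2^2=O(\tau^{j-1})$. By \eqref{eq:A1}, $j\ge\min(5,3+(j-1)/2)$. Hence $j=5$ and $A_2=O(\tau^2)$. The second row gives $B_3=O(\tau^4)$ and $A_2A_3=O(\tau^3)$. The third gives $B_4=O(\tau)$.

If $A_3(0)\ne0$, then $A_2=O(\tau^3)$. The third row would give $B_4=O(\tau^2)$ and then $A_3^2=O(\tau)$, which is absurd. So the fiber at $\tau=0$ is $y^3+x^5+B_0=0$, and its differential is a multiple of $dx/y^2$.
\end{proof}

\section{The Galois action at a cusp}\label{sec:galois}

From now on we assume $\delta\equiv0$ and seek a contradiction. Fix a cusp with four cylinders and its orthonormal frame $v_0,\dots,v_3$. We encode the frame in a tridiagonal matrix and let the Galois group permute the basis. This technique is due to Lee \cite[Section~3]{Lee1}, in the hyperelliptic case.

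\subsection{The tridiagonal matrix}

Put $t=v_1/v_0$. Its entries are distinct, because $x$ has degree three and each node has two preimages. Theorem~\ref{thm:alternative} and Lemma~\ref{lem:limit} give $\lambda_2=\pm\lambda_1^2$. By \eqref{eq:square}, multiplication by $t$, which is self-adjoint, has the matrix
\begin{equation}\label{eq:J}
 J=\begin{pmatrix}0&1&0&0\\1&\alpha_1&\varepsilon&0\\0&\varepsilon&\alpha_2&\rho\\0&0&\rho&\alpha_3\end{pmatrix},\qquad\varepsilon=\pm1,
\end{equation}
in the basis $(v_j)$. The vector $v_0$ is cyclic, so $\rho\ne0$. Explicitly,
\begin{align}
 v_1^2&=v_0(v_0+\alpha_1v_1+\varepsilon v_2),\tag{R1}\\
 v_1v_2&=v_0(\varepsilon v_1+\alpha_2v_2+\rho v_3),\tag{R2}\\
 v_1v_3&=v_0(\rho v_2+\alpha_3v_3).\tag{R3}
\end{align}

For $r\in\C^4$ with elementary symmetric functions $E_i$, define the vector
\[
 \Phi(r)=3r^2-2E_1r+4E_2-E_1^2.
\]

\begin{lemma}\label{lem:Phi}
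The vectors $v_2,v_3$ have no zero entries. The vector $r=v_3/v_2$ has distinct entries, and
\begin{equation}\label{eq:Phi}
 (mv_2)^2\ \text{is proportional to}\ \Phi(r).
\end{equation}
The set of entries of $r$ is not invariant under negation.
\end{lemma}

\begin{proof}
Choose a coordinate $\zeta$ on the normalization with $P=\infty$, such that $x$ is an affine function of $\zeta^3+p\zeta$ for some $p\in\C$. Let $\zeta_k^\pm$ be the preimages of the $k$th node. Put $d_k=\zeta_k^+-\zeta_k^-$ and $s_k=-\zeta_k^+-\zeta_k^-$. Then $s_k$ is the third point in the fiber of $x$ through this node. So the $s_k$ are distinct, and
\[
 \zeta_k^+\zeta_k^-=s_k^2+p,\qquad d_k^2=-(3s_k^2+4p).
\]
The quotient $((\zeta_k^+)^{n+1}-(\zeta_k^-)^{n+1})/d_k$ equals $g_n(s_k)$, where
\[
 g_0=1,\quad g_1=-s,\quad g_2=-p,\quad g_3=s^3+2ps,\quad g_4=-s^4-ps^2+p^2.
\]
The function $Y$ is a quintic in $\zeta$ with equal values at $\zeta_k^\pm$. Thus the $s_k$ are the roots of $g_4$ plus a combination of $g_0,\dots,g_3$. The coefficient of $s^2$ gives $p=\sum_{k<l}s_ks_l$.

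The stable form with residue vector $v$ has the expansion
\[
 \sum_{n\ge0}\Bigl(\sum_kv_kd_kg_n(s_k)\Bigr)\zeta^{-n-2}d\zeta.
\]
By Proposition~\ref{prop:HN}, the vector $(d_k/m_k)$ is orthogonal to $v_0,v_1,v_3$. Likewise $(d_ks_k/m_k)$ is orthogonal to $v_0,v_1$, and $(d_ks_k^3/m_k)$ to $v_0$. Hence $(d_k)$ is proportional to $mv_2$. So $v_2$ has no zero entry, and by (R3) neither does $v_3$. After rescaling $\zeta$, we also have $s_k=r_k+s_0$ for a constant $s_0$.

Put $e_k=m_kv_{0,k}v_{2,k}$. Then $\sum e_k=\sum e_kr_k=0$ by orthogonality. Since $\rho/r=t-\alpha_3$, also $\sum e_k/r_k=0$. So $e_k$ is proportional to $r_k/\prod_{l\ne k}(r_k-r_l)$. Consequently $\sum e_kr_k^2\ne0$ and $\sum e_kr_k^3=E_1\sum e_kr_k^2$. The relation $\sum e_ks_k^3=0$ now gives $s_0=-E_1/3$. Therefore $3s_k^2+4p=\Phi(r)_k$, which proves \eqref{eq:Phi}.

Suppose the entries of $r$ form two opposite pairs. Both $e_k$ and $\Phi(r)_k$ are then constant on each pair, and hence so is $v_{0,k}^2$. The circumferences take at most two values, contradicting Proposition~\ref{prop:cusp}.
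\end{proof}

Let $\varphi\in\Aut(\C)$ induce $\pi\in G$. The $m_k$ are rational, so $\varphi(v_j)=\pm v_{\pi(j)}$. Therefore the frame $v_j'=v_{\pi(j)}$ also satisfies \eqref{eq:Phi} and (R1)--(R3). We denote the latter relations by (R1$'$)--(R3$'$). Their constants satisfy
\[
 \alpha_i'=\pm\varphi(\alpha_i),\qquad\rho'=\pm\varphi(\rho),\qquad\varepsilon'=\pm1.
\]

Changing signs of the $v_j$, we arrange $\varepsilon=1$ and $\rho>0$. We remain free to change the signs of all three $\alpha_i$ at once. Put $Q=v_2/v_0$ and $N=v_3/v_0$. Then $1,t,Q,N$ is a basis of $\R^4$, and
\begin{equation}\label{eq:mult}
 Q=t^2-\alpha_1t-1,\qquad tQ=t+\alpha_2Q+\rho N,\qquad tN=\rho Q+\alpha_3N.
\end{equation}
The entries of $t$ are the roots of
\begin{equation}\label{eq:chi}
 \chi=\bigl((t-\alpha_2)(t-\alpha_3)-\rho^2\bigr)Q-t(t-\alpha_3).
\end{equation}

\subsection{Two permutations that force a symmetry}

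\begin{proposition}\label{prop:sym}
The group $G$ contains neither $(01)(23)$ nor $(0123)$.
\end{proposition}

\begin{proof}
\emph{The permutation $(01)(23)$.}
Relation (R1$'$) reads $1=t^2+\alpha_1't+\varepsilon'tN$. By \eqref{eq:mult}, this forces $\alpha_3=0$ and $\rho=1$. So $r=1/t$, and by \eqref{eq:chi} its entries are the roots of
\[
 r^4-E_1r^3+E_2r^2+E_1r+1.
\]
Comparing \eqref{eq:Phi} for the two frames gives $r^2\Phi(r)=\lambda\Phi(1/r)$ for a scalar $\lambda$. With $c=4E_2-E_1^2$, this means
\[
 3r^6-2E_1r^5+cr^4-\lambda(cr^2+2E_1r+3)=(r^4-E_1r^3+E_2r^2+E_1r+1)(3r^2+E_1r-3\lambda)
\]
as polynomials. The last factor is determined by the terms of degree $6$, $5$ and $0$. The terms of degree four give $E_2=-3\lambda$, and those of degree three then give $E_1=0$. So the entries of $r$ are invariant under negation, contrary to Lemma~\ref{lem:Phi}.

\emph{The permutation $(0123)$.}
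Relation (R3$'$) reads $Q=t(\rho'N+\alpha_3')$. Hence $\alpha_3=0$ and $\rho\rho'=1$. Thus $r=\rho/t$, and (R2) gives
\begin{equation}\label{eq:rv3}
 rv_3=v_2-v_0-(\alpha_2/\rho)v_3.
\end{equation}
So $v_1$ is orthogonal to $v_2$, $rv_2$ and $r^2v_2$. By \eqref{eq:Phi}, $\sum_km_k^3v_{1,k}v_{2,k}^3=0$. Applying $\varphi^{-1}$ gives $\sum_km_k^3v_{0,k}v_{1,k}^3=0$. Applying $\varphi^2$ to \eqref{eq:Phi} shows that $(mv_0)^2$ is proportional to $\Phi(t)$. Therefore
\[
 \bigl(t^3\Phi(t)v_0,v_0\bigr)_m=0.
\]
For $t$ we have $E_1=\alpha_1+\alpha_2$ and $E_2=\alpha_1\alpha_2-\rho^2-2$. The upper left entries of $J^3,J^4,J^5$ are
\[
\alpha_1,\qquad \alpha_1^2+2,\qquad \alpha_1^3+4\alpha_1+\alpha_2.
\]
Substitution yields
\[
 \alpha_2=-\alpha_1(4\rho^2+\alpha_2^2).
\]

For $i$ modulo $4$, let $a_i$ and $\rho_i$ be the values of $|\alpha_1|$ and $|\rho|$ for the frame $(v_{j+i})_j$. By \eqref{eq:rv3},
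\[
a_2=|\alpha_2|/\rho\ge4\rho_0a_0.
\]
The same argument applies to all four frames, so $a_{i+2}\ge4\rho_ia_i$ and $\rho_i\rho_{i+1}=1$. Multiplying the four inequalities gives $\prod a_i\ge256\prod a_i$. The $a_i$ are conjugate up to sign, so all of them vanish. Thus $J$ has zero diagonal, and its spectrum is invariant under negation. This again contradicts Lemma~\ref{lem:Phi}.
\end{proof}

\section{The six remaining matrices}\label{sec:six}

\begin{lemma}\label{lem:six}
Suppose that $G$ contains $(0132)$, $(012)$, $(013)$ or $(023)$. Up to a simultaneous sign change of the $\alpha_i$, the tuple $(\alpha_1,\alpha_2,\alpha_3,\rho^2)$ appears in Table~\ref{tab:six}.
\end{lemma}

\begin{proof}
We use two observations. First, $Q$ has no zero entry. So if $S$ is a polynomial of degree at most two, \eqref{eq:chi} shows that
\begin{equation}\label{eq:cancel}
 Q\,S(t)=\lambda\,t(t-\alpha_3)\ \text{in }\R^4\quad\Longrightarrow\quad S=\lambda\bigl((t-\alpha_2)(t-\alpha_3)-\rho^2\bigr).
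\end{equation}
Second, suppose that $\pi$ has order three and $\rho\rho'\in\Q_{>0}$. Then both $\varphi^2$ and $\varphi^3$ fix $\rho^2$, so $\rho'=\rho$.

\emph{The permutation $(0132)$.}
Relation (R2$'$) is $N=t(\varepsilon'N+\alpha_2'+\rho'Q)$. By \eqref{eq:mult},
\[
 \alpha_2'=-\rho',\qquad\varepsilon'\rho=-\rho'\alpha_2,\qquad\varepsilon'\alpha_3+\rho\rho'=1.
\]
The first equation gives $\alpha_2^2=\rho^2$. The second then gives $\rho'^2=1$, so $\rho=1$. We may take $\alpha_2=-1$, whence $\rho'=\varepsilon'$ and $\alpha_3=\varepsilon'-1$. Relation (R3$'$) is $NQ=t(\varepsilon'+\alpha_3'Q)$. Multiply by $t-\alpha_3$ and use \eqref{eq:cancel} to get
\[
 Q-\alpha_3't(t-\alpha_3)=\varepsilon'\bigl((t+1)(t-\alpha_3)-1\bigr).
\]
Thus $\alpha_3'=1-\varepsilon'$ and $Q=t^2+t-1$. This gives the first two rows.

\emph{The permutation $(012)$.}
Relation (R2$'$) is $Q=t(\varepsilon'Q+\alpha_2'+\rho'N)$, so
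\[
 \alpha_2'=-\varepsilon',\qquad\varepsilon'\alpha_2+\rho\rho'=1,\qquad\varepsilon'\rho=-\rho'\alpha_3.
\]
We may take $\alpha_2=-1$. Since $\rho\rho'\ne0$, we get $\varepsilon'=1$, $\rho=\rho'=\sqrt2$ and $\alpha_3=-1$. By \eqref{eq:cancel}, relations (R1$'$) and (R3$'$) give
\[
 Q-\alpha_1't=Q-\alpha_3't=t^2+2t-1.
\]
Hence $\alpha_1'=\alpha_3'=\pm1$ and $\alpha_1+\alpha_1'=-2$. As $\alpha_1^2=1$, we have $\alpha_1=-1$. This is the third row.

\emph{The permutation $(013)$.}
Relation (R3$'$) is $N=t(\rho'Q+\alpha_3')$. It gives $\alpha_2=0$, $\rho=\rho'=1$ and $\alpha_3'=-1$. We may take $\alpha_3=-1$. Relation (R2$'$) becomes $NQ=t(\varepsilon'N+1)$, so $Q-\varepsilon't=t^2+t-1$ by \eqref{eq:cancel}. Thus $\alpha_1\in\{0,-2\}$. If $\alpha_1=0$, then $-1$ is a common root of $Q$ and $\chi$, which is impossible. This leaves the fourth row.

\emph{The permutation $(023)$.}
Relation (R3$'$) is $t=Q(\rho'N+\alpha_3')$. By \eqref{eq:cancel},
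\[
 \rho\rho'Q+\alpha_3'(t-\alpha_3)=(t-\alpha_2)(t-\alpha_3)-\rho^2.
\]
Hence $\rho=\rho'=1$ and $Q(\alpha_3)=-1$. Relation (R2$'$) is $tN=Q(\varepsilon't+\alpha_2'N+1)$. Substituting $QN=t-\alpha_3'Q$ gives $\alpha_3=\varepsilon'$ and $\alpha_2'=-\varepsilon'$. We may take $\alpha_3=-1$. Then $\alpha_1=-1$ and $\alpha_2=\pm1$. These are the last two rows.
\end{proof}

\begin{proposition}\label{prop:six}
None of the six matrices occurs at a cusp.
\end{proposition}

\begin{proof}
The frame is orthonormal, so $m\sum_jv_j^2=1$. By \eqref{eq:Phi}, $m$ is proportional to
\[
 M=\Phi(r)\Bigl(1+\rho^2r^2+\frac{1+t^2}{Q^2}\Bigr),
\]
where we have rescaled $r$ to $1/(t-\alpha_3)$. In each of the six cases, $M$ is a rational function of $t$ with rational coefficients. Its values at two conjugate roots of $\chi$ have the same norm, and their ratio is a positive rational number. So these values must be equal.

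Table~\ref{tab:six} gives the factorization of $\chi$ over $\Q$ and the polynomial $\Phi$. Its last column lists the values of $M$, rounded to one decimal, at the two largest irrational roots of $\chi$. They differ in every row.
\end{proof}

\begin{table}[ht]
\centering
\begin{tabular}{@{}llll@{}}
\toprule
$(\alpha_1,\alpha_2,\alpha_3,\rho^2)$&$\chi$&$\Phi$&values of $M$\\
\midrule
$(-1,-1,0,1)$&$(t-1)(t+1)(t^2+2t-1)$&$3r^2-4r-12$&$-57.0,\ -23.0$\\
$(-1,-1,-2,1)$&$t^4+4t^3+2t^2-4t-1$&$3r^2-8r-24$&$-171.3,\ -57.3$\\
$(-1,-1,-1,2)$&$(t-1)(t^3+4t^2+3t-1)$&$3r^2+3r-41/4$&$-26.6,\ -65.2$\\
$(-2,0,-1,1)$&$(t-1)(t^3+4t^2+3t-1)$&$3r^2+3r-41/4$&$-41.4,\ -12.9$\\
$(-1,-1,-1,1)$&$t(t^3+3t^2-3)$&$3r^2+4r-16$&$-70.9,\ -50.9$\\
$(-1,1,-1,1)$&$(t+2)(t^3-t^2-2t+1)$&$3r^2+8r-20$&$-23.2,\ -141.8$\\
\bottomrule
\end{tabular}
\medskip
\caption{The six matrices and their moduli.}\label{tab:six}
\end{table}

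\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $C$ have $d\ge3$, and suppose $\delta\equiv0$. If $d=4$, then $G$ is transitive, so it contains the normal Klein four-group or is cyclic of order four. In either case it contains $(01)(23)$, $(0123)$ or $(0132)$. If $d=3$, then $G$ contains $(012)$, $(013)$ or $(023)$. Proposition~\ref{prop:sym}, Lemma~\ref{lem:six} and Proposition~\ref{prop:six} exclude all of these.

Hence $\delta\not\equiv0$, and $C$ is generated by \eqref{eq:E8} by Theorem~\ref{thm:alternative}. Conversely, \eqref{eq:E8} is a Veech surface with quartic trace field \cite{Vor,KS,Lei}. This proves both statements.
\end{proof}

\end{document}
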